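\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Oh}{\mathcal{O}}
\newcommand{\poly}{\mathsf{poly}}
\newcommand{\NP}{\mathrm{NP}}
\newcommand{\coNP}{\mathrm{coNP}}
\newcommand{\AM}{\mathrm{AM}}
\newcommand{\adv}{/\mathrm{poly}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ff}{\mathbb{F}}
\newcommand{\defproblem}[4]{\par\medskip\noindent\fbox{\begin{minipage}{0.97\textwidth}
\textsc{#1}\hfill\textbf{Parameter:} #4\\ \textbf{Input:} #2\\ \textbf{Question:} #3
\end{minipage}}\par\medskip}

\title{Uniform Kernelization Lower Bounds\\ via Fast Witness Verification}
\author{Claude}
\date{Autonomous unpublished manuscript}

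\begin{document}
\maketitle

\begin{abstract}
Lower bounds on kernel size rest on the non-uniform assumption $\NP\not\subseteq\coNP\adv$, through the theorems of Fortnow and Santhanam and of Drucker. We remove the advice from both theorems. We show that a deterministic OR-compression for satisfiability implies $\NP=\coNP$. Hence $\NP\ne\coNP$ suffices to rule out polynomial kernels for \textsc{$k$-Path} and for all WK[1]-hard problems, as well as kernels of size $\Oh(k^{2-\eps})$ for \textsc{Vertex Cover}. For AND-compressions and for randomized compressions we obtain $\coNP\subseteq\AM$.

Our starting point is the description of WK[1] by short witnesses that are checked with a few probes into a large table. We prove that, unless $\coNP\subseteq\AM$, such a table cannot be deterministically shortened by even one bit, already when the verifier makes a single probe. This also gives sharper bounds than were known under the non-uniform assumption. For example, an $N$-vertex instance of \textsc{Independent Set} cannot be compressed to $\binom N2-N^{3/2+\eps}$ bits, and \textsc{$d$-CNF-SAT} on $N$ variables cannot be compressed to $o(N^d)$ bits.
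\end{abstract}

\section{Introduction}

A kernel is a polynomial-time algorithm that replaces an instance of a parameterized problem with an equivalent one of size bounded in terms of the parameter~\cite{book}. If $\mathrm P=\NP$, then every problem in NP has a kernel of constant size, so lower bounds for such problems require a complexity assumption. Since 2008, nearly all of them have used the same one.

Bodlaender, Downey, Fellows, and Hermelin~\cite{BDFH} observed that a polynomial kernel for a problem such as \textsc{$k$-Path} or \textsc{Treewidth} would turn many instances of SAT into one short string that determines their OR or their AND. Fortnow and Santhanam~\cite{FS} (for OR) and Drucker~\cite{Drucker} (for AND) proved that this implies $\NP\subseteq\coNP\adv$. Dell and van Melkebeek~\cite{DvM} extended the method to polynomial bounds, such as $k^{2-\eps}$ for \textsc{Vertex Cover}.

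\paragraph{Which assumption is needed?}
A kernel is a uniform algorithm, whereas $\NP\not\subseteq\coNP\adv$ is a lower bound for nondeterministic circuits. Its failure collapses the polynomial hierarchy to the third level~\cite{Yap}, but is not known to collapse it to the first or the second. This leaves a basic question open: can polynomial kernels be excluded under a uniform assumption about NP itself, such as $\NP\ne\coNP$? The known proofs do not answer it. They use a greedy or minimax argument to find a small family of strings that serves all inputs of a given length, and then supply this family as advice.

\paragraph{Verifiers that read one bit.}
W{\l}odarczyk~\cite{Wlo}, building on Hermelin et al.~\cite{HKSWW}, describes the class WK[1] by witness verification protocols. The input is preprocessed into a large data structure, and a short witness is checked by reading a tiny part of it. He uses this description for upper bounds, namely to model problems as integer linear programs with few constraints.

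We use the simplest such protocol for lower bounds. The data structure is a table $T$ of bits. The witness is a satisfying assignment $w$ of a circuit, and the verifier reads one cell of $T$, whose address depends on $w$. A compression that shortens the table must give the same output on two different tables. Such a collision can be \emph{checked} in polynomial time without knowing what the output means, and it says something about $w$. For instance, if $w$ is unique, then it cannot address a cell in which the two tables differ. We show that polynomially many collisions suffice to certify that there is no witness at all. The collisions take over the role of the advice.

\paragraph{Related work.}
Chen, Flum, and M\"uller~\cite{CFM} and Fernau et al.~\cite{Fernau} obtained lower bounds from $\mathrm P\ne\NP$, but only for kernels that increase the parameter by at most an additive constant.

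Our proofs combine several known ideas. Harnik and Naor~\cite{HN}, adapting an argument from~\cite{IKO}, built collision-resistant hash functions from a compression for SAT and a one-way function. In their analysis a collision rules out one value of a committed index, and we use collisions in the same way. Pruning the self-reduction tree of SAT goes back to Berman~\cite{Berman} and Fortune~\cite{Fortune}. Sivakumar~\cite{Siv} recovered a unique satisfying assignment by excluding values of short functions of it. The use of mutual information and statistical distance for randomized compressions follows Drucker~\cite{Drucker} and Dell~\cite{Dell}.

\subsection{Our contribution}

An \emph{OR-compression} maps $t$ Boolean circuits of size at most $s$, in polynomial time, to a string of $t^{1-\delta}\cdot\poly(s)$ bits that determines whether at least one of them is satisfiable. Here $\delta>0$ is any constant. Formal definitions are given in Section~\ref{sec:prelim}.

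\begin{theorem}\label{thm:or}
If there is a deterministic OR-compression, then $\NP=\coNP$.
\end{theorem}

The proof is short and elementary. It applies to existing OR-compositions without any change to them, and it puts no restriction on the output parameter of a kernel.

\begin{corollary}\label{cor:or}
Assume $\NP\ne\coNP$ and let $Q$ be a parameterized problem.
\begin{enumerate}
\item If $Q$ is WK[1]-hard, or if an NP-hard language OR-cross-composes into $Q$, then $Q$ has no deterministic polynomial compression. In particular, it has no polynomial kernel.
\item If an NP-hard language OR-cross-composes into $Q$ with cost $t^{1/d+o(1)}$, then $Q$ has no deterministic compression of size $\Oh(k^{d-\eps})$ for any $\eps>0$.
\end{enumerate}
\end{corollary}

The first item covers \textsc{$k$-Path}~\cite{BDFH}, \textsc{Steiner Tree} and \textsc{Connected Vertex Cover}~\cite{HKSWW}, \textsc{ILP Feasibility} parameterized by the number of constraints~\cite{Wlo}, and \textsc{Directed Feedback Vertex Set}, which was recently shown to be WK[1]-hard~\cite{DFVS}. By the reductions in~\cite{DvM}, the second item covers \textsc{Vertex Cover} with $d=2$, and \textsc{$d$-Hitting Set} and \textsc{$d$-CNF-SAT} with $d\ge3$.

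Next, we treat AND-compressions, which govern problems such as \textsc{Treewidth}, and we allow randomization with two-sided error.

\begin{theorem}\label{thm:and}
If there is a randomized OR-compression or a randomized AND-compression, then $\coNP\subseteq\AM$.
\end{theorem}

Since $\AM\subseteq\NP\adv$, this conclusion implies the usual one. It also collapses the polynomial hierarchy to AM~\cite{BHZ}. The assumptions are thus ordered as follows:
\[
\NP\not\subseteq\coNP\adv\ \Longrightarrow\ \coNP\not\subseteq\AM\ \Longrightarrow\ \NP\ne\coNP\ \Longrightarrow\ \mathrm P\ne\NP .
\]

A composition stores each of its instances in full, and this costs a factor $k^\eps$ in the resulting bound. A table stores only one bit per cell, which lets us avoid the loss.

\begin{theorem}\label{thm:sharp}
Assume $\coNP\not\subseteq\AM$, and fix $\eps>0$ and $d\ge3$.
\begin{enumerate}
\item \textsc{Independent Set} on $N$-vertex graphs has no deterministic compression of size $\binom N2-N^{3/2+\eps}$.
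\item \textsc{Vertex Cover} has no randomized compression of size $o(k^2)$.
\item \textsc{$d$-CNF-SAT} on $N$ variables has no randomized compression of size $o(N^d)$, and \textsc{$d$-Hitting Set} has none of size $o(k^d)$.
\end{enumerate}
\end{theorem}

So the adjacency matrix is an optimal compression for \textsc{Independent Set}, including the leading constant. The bounds for \textsc{Vertex Cover} and \textsc{$d$-CNF-SAT} are tight up to constant factors, by the $2k$-vertex kernel~\cite{book} and by the characteristic vector of the set of clauses. The bounds in~\cite{DvM} are $N^{2-\eps}$, $k^{2-\eps}$, $N^{d-\eps}$, and $k^{d-\eps}$, respectively, under the stronger assumption.

We consider many-one compressions only. The results of~\cite{DvM} also hold for oracle communication protocols, where a non-uniform assumption is unavoidable (see Section~\ref{sec:conclusion}). Drucker~\cite{Drucker} additionally places NP in non-uniform SZK, and we do not make that statement uniform.

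\paragraph{Organization of the paper.}
Section~\ref{sec:prelim} collects definitions and known results. Theorem~\ref{thm:or} and Corollary~\ref{cor:or} are proved in Section~\ref{sec:or}. Section~\ref{sec:lookup} establishes the lower bound for one-probe verifiers, from which Section~\ref{sec:apps} derives Theorems~\ref{thm:and} and~\ref{thm:sharp}.

\section{Preliminaries}\label{sec:prelim}

Circuits are Boolean and have fan-in two. The size $|C|$ of a circuit is the length of its encoding. We assume that it is at least $2$ and at least the total number of inputs, gates, and outputs. Logarithms are binary.

\paragraph{Compressions.}
A \emph{compression} for a problem is a polynomial-time algorithm $f$ together with an arbitrary language $R$, such that $f(x)\in R$ if and only if $x$ is a yes-instance. Its \emph{size} is a bound on the number of output bits, required for all sufficiently large values of the parameter. Every kernel is a compression. A \emph{randomized} compression must be correct with probability at least $2/3$ on every input and must always obey the size bound. Deterministic compressions are a special case.

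\begin{definition}
An \emph{OR-compression} is a compression for the problem of deciding whether at least one of $t\ge1$ given circuits is satisfiable, which outputs at most $t^{1-\delta}s^c$ bits when all the circuits have size at most $s$. Here $\delta\in(0,1]$ and $c$ are constants. An \emph{AND-compression} is defined likewise for the question whether all the circuits are satisfiable.
\end{definition}

An \emph{OR-cross-composition of cost $\gamma(t)$} from a language $L$ into a parameterized problem $Q$~\cite{BJK} has two components. The first is an equivalence relation, decidable in polynomial time, with $\poly(s)$ classes on the strings of length at most $s$. The second is a polynomial-time algorithm that maps $t$ equivalent strings of length at most $s$ to an instance of $Q$ with parameter at most $\gamma(t)\cdot\poly(s)$. The output is a yes-instance exactly when one of the strings is in $L$. If no cost is specified, then $\gamma$ is polylogarithmic. AND-cross-compositions are analogous. The following observation is standard.

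\begin{lemma}\label{lem:cross}
Suppose that an NP-hard language $L$ has an OR-cross-composition of cost $\gamma$ into $Q$, that $Q$ has a deterministic compression of size $\Oh(k^e)$, and that $\gamma(t)^e=\Oh(t^{1-\delta})$ for some $\delta\in(0,1]$. Then there is a deterministic OR-compression. The same holds with AND in place of OR, and with ``randomized'' in place of ``deterministic''.
\end{lemma}
\begin{proof}
Reduce each circuit to $L$ and split the results into $\poly(s)$ equivalence classes. Compose and compress each class, and output the tuple of results. It has $t^{1-\delta}\poly(s)$ bits and determines the answer. In the randomized case, compress each class $\Oh(\log s)$ times and let the target language take the majority within each class.
\end{proof}

\paragraph{Class WK[1].}
A problem is WK[1]-hard if every problem in WK[1] reduces to it in polynomial time with at most a polynomial increase of the parameter. We only need the following description of the class.

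\begin{proposition}[\cite{Wlo}, implicit in~\cite{HKSWW}]\label{prop:wk}
A parameterized problem is in WK[1] if and only if it is decidable in time $2^{\poly(k)}|I|^{\Oh(1)}$ and has a protocol of the following kind. A polynomial-time algorithm turns $(I,k)$ into a string. A verifier has random access to this string and to a witness of length $\poly(k,\log|I|)$, and runs in time $\poly(k,\log|I|)$. It accepts some witness exactly when $(I,k)$ is a yes-instance.
\end{proposition}

\paragraph{Arthur--Merlin protocols.}
A language is in AM if and only if it has a public-coin interactive proof with a constant number of rounds, and the error of an AM protocol can be made exponentially small by parallel repetition~\cite{BM}. The next two facts are not needed for Theorem~\ref{thm:or}.

\begin{proposition}[\cite{VV}]\label{prop:vv}
There is a randomized polynomial-time algorithm that maps a circuit $\varphi$ with $v$ inputs to a circuit $\psi$ as follows. If $\varphi$ is unsatisfiable, then so is $\psi$. Otherwise $\psi$ has exactly one satisfying assignment with probability $\Omega(1/v)$.
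\end{proposition}

Let $\Delta(D_0,D_1)=\max_E|D_0(E)-D_1(E)|$ be the statistical distance of two distributions.

\begin{proposition}[\cite{SV,AH}]\label{prop:sd}
There is an AM protocol whose input is a pair of circuits sampling distributions $D_0,D_1$, and in which the maximum acceptance probability is at least $2/3$ if $\Delta(D_0,D_1)\le1/10$ and at most $1/3$ if $\Delta(D_0,D_1)\ge1/3$.
\end{proposition}

Indeed, since $(1/3)^2>1/10$, this promise problem and its complement have statistical zero-knowledge proofs~\cite{SV}, and problems with such proofs are in AM~\cite{AH}.

\section{OR-compression implies NP $=$ coNP}\label{sec:or}

In this section the table is a set $A$ of prefixes, and a witness is a satisfying assignment whose prefix is listed in $A$. The existence of a witness is an OR of $|A|$ instances of SAT.

\begin{proof}[Proof of Theorem~\ref{thm:or}]
Let $(f,R)$ be a deterministic OR-compression with constants $\delta,c$. We give a nondeterministic polynomial-time algorithm that accepts exactly the unsatisfiable circuits.

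Let $\varphi$ be a circuit with $v$ inputs. For a binary string $p$ of length at most $v$, let $\varphi_p$ be a circuit accepting those satisfying assignments of $\varphi$ that begin with $p$. All these circuits have size at most some $s=\poly(|\varphi|)$. Call $p$ \emph{good} if $\varphi_p$ is satisfiable. For a nonempty set $A$ of strings, let $F(A)$ be the output of $f$ on the circuits $\varphi_p$, $p\in A$, listed in the lexicographic order of $p$. Then
\begin{equation}\label{eq:or}
F(A)\in R\iff A\text{ contains a good string.}
\end{equation}
Fix an integer $t=\poly(s)$ with $t^{1-\delta}s^c\le t-2$. The algorithm starts with the set $P$ containing only the empty string. For $i=1,\dots,v$ it performs two steps.
\begin{enumerate}
\item Replace $P$ with $\{p0,\,p1 : p\in P\}$.
\item While $|P|\ge t$, guess nonempty sets $A,B\subseteq P$ and a string $p\in A\setminus B$. Reject if $F(A)\ne F(B)$. Otherwise delete $p$ from $P$.
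\end{enumerate}
At the end $P$ consists of complete assignments, and the algorithm accepts if none of them satisfies $\varphi$. We always have $|P|<2t$, so the running time is polynomial. Note that the algorithm never tests membership in $R$.

Suppose that $\varphi$ is satisfiable. We claim that $P$ always contains a good string. This holds initially and is preserved by step~1. Suppose that step~2 deletes a good string $p$. By~\eqref{eq:or} we have $F(A)\in R$. As $F(B)=F(A)$, the set $B$ also contains a good string, and $B\subseteq P\setminus\{p\}$. This proves the claim. Hence every computation that reaches the end finds a satisfying assignment in $P$ and rejects.

Suppose that $\varphi$ is unsatisfiable. It suffices to show that step~2 always has a successful guess. Fix $t$ strings of $P$. They form $2^t-1$ nonempty subsets, and $F$ maps each subset to one of the $2^{t-1}-1$ strings of length at most $t-2$. So $F(A)=F(B)$ for two different nonempty subsets $A,B$. After swapping them if necessary, $A\setminus B$ is nonempty. Therefore some computation reaches the end, and it accepts.

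Unsatisfiability is coNP-complete, so $\NP=\coNP$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:or}]
The claims about cross-compositions follow from Lemma~\ref{lem:cross} and Theorem~\ref{thm:or}. For the second item, note that $(t^{1/d+o(1)})^{d-\eps}=\Oh(t^{1-\eps/(2d)})$ for $0<\eps<d$.

Now consider the problem of deciding whether one of $t$ circuits is satisfiable, parameterized by their maximum size $s$. It is decidable in time $2^s\poly(s,t)$. Store the circuits in an array, and let a witness consist of an index and an assignment. Such a witness is verified in time $\poly(s,\log t)$, so the problem is in WK[1] by Proposition~\ref{prop:wk}. If $Q$ is WK[1]-hard, then the reduction to $Q$ followed by a polynomial compression for $Q$ is an OR-compression with $\poly(s)$ output bits, and Theorem~\ref{thm:or} applies.
\end{proof}

\section{Verification with One Probe}\label{sec:lookup}

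An \emph{address circuit} $C$ reads a string $w$ and outputs a validity bit and a $b$-bit address. We write $n=2^b$ and identify the addresses with $0,\dots,n-1$ and with the vectors of $\ff_2^b$. Let $S(C)$ be the set of addresses produced on valid inputs. We say that $C$ \emph{points to} $j$ if $S(C)=\{j\}$.

\defproblem{Table Lookup}{address circuit $C$ with $n$ addresses, table $T\in\{0,1\}^n$}{is $T_j=1$ for some $j\in S(C)$?}{$|C|$}

This is the protocol of Proposition~\ref{prop:wk} with a single probe into the table. Our lower bound holds even for compressions that need to be correct only when the probed cell is unique.

\begin{definition}
A \emph{sketch} is a polynomial-time algorithm $K$ together with a language $R$ such that, whenever $C$ points to an address $j$, we have $K(C,T)\in R$ if and only if $T_j=1$. A randomized sketch must satisfy this with probability at least $2/3$ for each such pair $(C,T)$. The sketch has \emph{length} $\ell(n)$ if there is a constant $c$ such that $K$ outputs at most $\ell(n)$ bits on all inputs with $n\ge|C|^c$.
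\end{definition}

\begin{theorem}\label{thm:lookup}
If there is a deterministic sketch of length $n-1$, or a randomized sketch of length $n/200$, then $\coNP\subseteq\AM$.
\end{theorem}

For the rest of this section fix such a sketch $(K,R)$ with constant $c$, and call $C$ \emph{small} if $n\ge|C|^c$. We may assume $c\ge9$, so that $n\ge512$ for every small circuit.

\subsection{Hidden addresses}

In the deterministic case, an address $j$ is \emph{hidden} for $C$ if there are tables $T,T'$ with $T_j\ne T'_j$ and $K(C,T)=K(C,T')$. In the randomized case, let $D_{j,\beta}$ be the distribution of $K(C,T)$ for a uniformly random table $T$ with $T_j=\beta$. Then $j$ is \emph{hidden} for $C$ if $\Delta(D_{j,0},D_{j,1})\le1/10$.

\begin{lemma}\label{lem:exists}
Every small address circuit has a hidden address.
\end{lemma}
\begin{proof}
In the deterministic case there are $2^n$ tables and only $2^n-1$ strings of length at most $n-1$. So two tables have the same sketch, and any address at which they differ is hidden.

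In the randomized case, let $T$ be uniform and $Z=K(C,T)$. The bits of $T$ are independent and $Z$ takes fewer than $2^{n/200+1}$ values. Hence the mutual information satisfies
\[
\sum_j I(T_j;Z)\le I(T;Z)\le n/200+1\le0.007\,n .
\]
Choose $j$ with $I(T_j;Z)\le0.007$ and let $\Delta=\Delta(D_{j,0},D_{j,1})$. The quantity $I(T_j;Z)$ is the average Kullback--Leibler divergence of $D_{j,0}$ and $D_{j,1}$ from their even mixture. Both are at distance $\Delta/2$ from the mixture, so Pinsker's inequality gives $I(T_j;Z)\ge\Delta^2/(2\ln2)$. Therefore $\Delta^2\le0.014\ln2<0.01$.
\end{proof}

\begin{lemma}\label{lem:check}
There is an AM protocol with input $(C,j)$ and running time $\poly(|C|,n)$ whose maximum acceptance probability is at least $2/3$ if $j$ is hidden for $C$, and at most $1/3$ if $C$ points to $j$.
\end{lemma}
\begin{proof}
In the deterministic case Merlin sends $T,T'$, and Arthur checks that $T_j\ne T'_j$ and $K(C,T)=K(C,T')$. If $C$ points to $j$ and $T_j\ne T'_j$, then exactly one of the two sketches is in $R$, so the check fails.

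In the randomized case, both $D_{j,0}$ and $D_{j,1}$ are sampled by circuits constructible in time $\poly(|C|,n)$, after padding the outputs injectively to a common length. If $C$ points to $j$, then $D_{j,1}(R)\ge2/3$ and $D_{j,0}(R)\le1/3$, so the distance is at least $1/3$. We apply Proposition~\ref{prop:sd}.
\end{proof}

\subsection{Refutations}

We again prune a list of prefixes. We have no control over which address is hidden, so we hash the list in such a way that every address is occupied.

\begin{lemma}\label{lem:onto}
If $P\subseteq\ff_2^i$ and $|P|>n^2$, where $n=2^b$, then some affine map $h\colon\ff_2^i\to\ff_2^b$ satisfies $h(P)=\ff_2^b$.
\end{lemma}
\begin{proof}
The values of a uniformly random affine map are uniform and pairwise independent. For a fixed address $j$, the number of $p\in P$ with $h(p)=j$ thus has mean $\mu=|P|/n>n$ and variance at most $\mu$. By Chebyshev's inequality it is zero with probability at most $1/\mu<1/n$. A union bound over the $n$ addresses finishes the proof.
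\end{proof}

Let $\psi$ be a circuit with $v$ inputs. For $i\le v$ and an affine map $h\colon\ff_2^i\to\ff_2^b$, let $C_{\psi,h}$ be the address circuit that declares $w$ valid when $\psi(w)=1$ and outputs the address $h(w_1,\dots,w_i)$. Its size is $\poly(|\psi|,b)$. We can therefore fix $b=\Oh(\log|\psi|)$ such that all the circuits $C_{\psi,h}$ are small. Then $n=2^b$ is polynomial in $|\psi|$.

A \emph{refutation} of $\psi$ is a sequence of at most $vn^2$ pairs $(h,j)$ on which the following deterministic procedure succeeds. Start with the set $P$ containing only the empty string. For $i=1,\dots,v$:
\begin{enumerate}
\item Replace $P$ with $\{p0,\,p1:p\in P\}$.
\item While $|P|>n^2$, read the next pair $(h,j)$. Fail unless it exists, $h\colon\ff_2^i\to\ff_2^b$ is affine, and $j\in h(P)$. Delete from $P$ all strings $p$ with $h(p)=j$.
\end{enumerate}
The procedure succeeds if it reaches the end and no string in $P$ satisfies $\psi$. We always have $|P|\le2n^2$, and each pair deletes at least one string. So at most $n^2$ pairs are read for each $i$, and the procedure runs in polynomial time.

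\begin{lemma}\label{lem:refute}
\begin{enumerate}
\item If $\psi$ is unsatisfiable, then it has a refutation in which $j$ is hidden for $C_{\psi,h}$ for every pair $(h,j)$.
\item If $\psi$ has exactly one satisfying assignment, then every refutation of $\psi$ contains a pair $(h,j)$ such that $C_{\psi,h}$ points to $j$.
\end{enumerate}
\end{lemma}
\begin{proof}
For the first claim, whenever $|P|>n^2$, take $h$ from Lemma~\ref{lem:onto} and then a hidden address $j$ for $C_{\psi,h}$ from Lemma~\ref{lem:exists}. We have $j\in h(P)$, so the procedure does not fail. The final test is passed because $\psi$ is unsatisfiable.

For the second claim, let $w$ be the satisfying assignment. It is absent from the final set $P$, so some pair $(h,j)$ deleted a prefix $w_1\dots w_i$. Then $h(w_1,\dots,w_i)=j$. Since $w$ is the only valid input of $C_{\psi,h}$, this circuit points to $j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lookup}]
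We give a protocol for the unsatisfiability of a circuit $\varphi$.
\begin{enumerate}
\item Using public coins, Arthur runs the algorithm of Proposition~\ref{prop:vv} independently $m=\Oh(|\varphi|)$ times and obtains $\psi_1,\dots,\psi_m$. The number $m$ is chosen so that, if $\varphi$ is satisfiable, then with probability at least $9/10$ some $\psi_a$ has exactly one satisfying assignment.
\item Merlin sends a refutation of each $\psi_a$, and Arthur checks them.
\item For all $a$ and all pairs $(h,j)$ in the refutation of $\psi_a$, they run the protocol of Lemma~\ref{lem:check} on $(C_{\psi_a,h},j)$. These polynomially many runs are executed in parallel and amplified so that their errors sum to at most $1/10$. Arthur accepts if all of them accept.
\end{enumerate}
If $\varphi$ is unsatisfiable, then so is each $\psi_a$. By the first part of Lemma~\ref{lem:refute}, Merlin can make Arthur accept with probability at least $9/10$.

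Suppose that $\varphi$ is satisfiable. With probability at least $9/10$, some $\psi_a$ has exactly one satisfying assignment. If in this case the check in step~2 is passed, then by the second part of Lemma~\ref{lem:refute} one of the runs in step~3 concerns a circuit that points to the given address. That run accepts with probability at most $1/10$. So Arthur accepts with probability at most $1/5$.

The protocol has public coins and a constant number of rounds, hence $\coNP\subseteq\AM$.
\end{proof}

\section{Encoding a Lookup}\label{sec:apps}

By Theorem~\ref{thm:lookup}, a lower bound for a problem follows once we express a single table lookup in it. We will repeatedly enlarge the constant $c$ in the condition $n\ge|C|^c$. This makes $n$ as large as needed, and makes any fixed polynomial in $|C|$ smaller than any fixed positive power of $n$.

\subsection{AND-compressions and randomized compressions}

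\begin{proof}[Proof of Theorem~\ref{thm:and}]
Given $(C,T)$, we build circuits $\varphi_0,\dots,\varphi_{n-1}$ of size $\poly(|C|)$ and output their compression. To check correctness, assume that $C$ points to $j^*$.

For OR, let $\varphi_j$ be a fixed unsatisfiable circuit if $T_j=0$. If $T_j=1$, let it accept the valid inputs of $C$ with address $j$. Only $\varphi_{j^*}$ can be satisfiable, and it is satisfiable exactly when $T_{j^*}=1$.

For AND, let $\varphi_j$ be a fixed satisfiable circuit if $T_j=1$. If $T_j=0$, let it accept the valid inputs of $C$ with address \emph{different from} $j$. Every $\varphi_j$ with $j\ne j^*$ is satisfiable, and $\varphi_{j^*}$ is satisfiable exactly when $T_{j^*}=1$.

In both cases we get a randomized sketch. On every input it outputs at most $n^{1-\delta}\poly(|C|)$ bits, which is at most $n/200$ when $n\ge|C|^c$ for a large enough $c$. We apply Theorem~\ref{thm:lookup}.
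\end{proof}

\subsection{Independent Set and Vertex Cover}

\defproblem{Independent Set}{graph $G$ on $N$ vertices, integer $\kappa\le N$}{does $G$ contain $\kappa$ pairwise non-adjacent vertices?}{$N$}

We write the table into the adjacency matrix and spend only a small number of extra vertices on the verifier.

\begin{lemma}\label{lem:is}
An instance $(C,T)$ of \textsc{Table Lookup} can be transformed in polynomial time into an equivalent instance of \textsc{Independent Set} on $N$ vertices such that
\[
q^2\le N\qquad\text{and}\qquad N^2/2\le n+10q^3r^2,
\]
where $q=\Theta(n^{1/4})$ and $r\le\poly(|C|)$ are positive integers.
\end{lemma}
\begin{proof}
Let $q\ge2$ be the least integer with $q^2\binom q2\ge n$, and let $U=\{0,\dots,q-1\}^2$. The first coordinate splits $U$ into $q$ \emph{rows}. For $a=(x,y)$ and $a'=(x',y')$ with $x<x'$, put
\[
\mathrm{ind}(a,a')=\Big(\tbinom{x'}2+x\Big)q^2+yq+y'.
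\]
This numbers the pairs of vertices from different rows bijectively by $0,\dots,q^2\binom q2-1$. Make each row a clique. Join two vertices from different rows by an edge unless their index $j$ satisfies $j<n$ and $T_j=1$.

\emph{The verifier.} Encode each $u\in U$ by $\lambda=2\lceil\log q\rceil$ bits $u[1],\dots,u[\lambda]$. Build a circuit with inputs $w,a,a'$ that accepts when $a,a'\in U$, the row of $a$ precedes that of $a'$, and $w$ is a valid input of $C$ with address $\mathrm{ind}(a,a')$. For all $i,i'\in\{1,\dots,\lambda\}$ and $\beta,\beta'\in\{0,1\}$, add a gate $z(i,i',\beta,\beta')$ that is true when
\[
(a[i],a[i'])\ne(\beta,\beta')\quad\text{and}\quad(a'[i],a'[i'])\ne(\beta,\beta').
\]
For $u\in U$ let $Z(u)=\{z(i,i',u[i],u[i']):1\le i,i'\le\lambda\}$. If $u\in\{a,a'\}$, then all gates in $Z(u)$ are false. Otherwise one of them is true, as we can choose $i$ with $u[i]\ne a[i]$ and $i'$ with $u[i']\ne a'[i']$.

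Let $\Phi$ be the standard 3-CNF formula, with a variable for each input and gate, whose satisfying assignments are the accepting computations of this circuit. Let $r$ be its number of variables plus its number of clauses. Since $\log n\le|C|$, we have $r\le\poly(|C|)$.

\emph{The graph.} For each variable of $\Phi$ create two adjacent vertices, one for each of its literals. For each clause create a clique with one vertex per literal of the clause, and join that vertex to the variable's vertex for the opposite literal. These new vertices form $r$ cliques of size at most three. An independent set meeting all $r$ cliques selects a satisfying assignment of $\Phi$, and every satisfying assignment arises in this way. Join each $u\in U$ to the vertices of the positive literals of the variables in $Z(u)$. Finally, replace each vertex outside $U$ by $q$ pairwise non-adjacent copies, where copies inherit all adjacencies. We call the sets obtained from the $r$ cliques \emph{blocks}, and we set $\kappa=qr+2$.

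\emph{Correctness.} Suppose that $T_j=1$ for some $j\in S(C)$. Take a satisfying assignment of $\Phi$ with $\mathrm{ind}(a,a')=j$. It gives an independent set with $q$ vertices in every block. The vertices $a,a'$ are non-adjacent and all variables in $Z(a)\cup Z(a')$ are false, so both vertices can be added.

Conversely, let $X$ be an independent set of size $qr+2$. It has at most $q$ vertices in each block, and at most $q$ vertices in $U$ because the rows are cliques. If it missed a block, then $|X|\le q(r-1)+q=qr$. So $X$ meets all blocks and selects a satisfying assignment of $\Phi$, with inputs $w,a,a'$. Every $u\in U\setminus\{a,a'\}$ has a true variable in $Z(u)$, and therefore a neighbor in $X$. As $|X\cap U|\ge2$, we get $X\cap U=\{a,a'\}$. Hence $T_j=1$ for $j=\mathrm{ind}(a,a')\in S(C)$.

\emph{Size.} We have $q^2\le N\le q^2+3qr$. The choice of $q$ gives $n>(q-1)^3(q-2)/2\ge(q^4-5q^3)/2$. Thus
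\[
N^2/2\le q^4/2+3q^3r+\tfrac92q^2r^2\le n+\tfrac52q^3+3q^3r+\tfrac92q^2r^2\le n+10q^3r^2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}, items 1 and 2]
For item~1, apply Lemma~\ref{lem:is} and then the supposed compression. If $n\ge|C|^c$ for a large enough $c$, then $q^{2\eps}\ge11r^2$, and so $N^{3/2+\eps}\ge q^{3+2\eps}\ge11q^3r^2$. The output then has at most $n-q^3r^2\le n-1$ bits. This is a deterministic sketch of length $n-1$, and Theorem~\ref{thm:lookup} gives $\coNP\subseteq\AM$.

For item~2, ask instead for a vertex cover of size $k=N-\kappa$. For a large enough $c$ we have $10q^3r^2\le n$, and hence $k^2\le N^2\le4n$. A randomized compression of size $o(k^2)$ therefore outputs at most $n/200$ bits once $n$ is large, and Theorem~\ref{thm:lookup} applies again.
\end{proof}

\subsection{Satisfiability and Hitting Set}

In \textsc{$d$-CNF-SAT} each clause has at most $d$ literals. In \textsc{$d$-Hitting Set} we are given sets of size at most $d$ and ask for at most $k$ elements that together meet all of them.

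\begin{proof}[Proof of Theorem~\ref{thm:sharp}, item 3]
Given $(C,T)$ with $n=2^b$, let $q=2^{\lceil b/d\rceil}\le2n^{1/d}$. Write each address $j$ as $d$ digits $j_1,\dots,j_d$ in base $q$. Extend $C$ with gates $x_{i,a}$, for $1\le i\le d$ and $0\le a<q$, where $x_{i,a}$ is true exactly when the $i$-th digit of the output address equals $a$. Using a binary tree of conjunctions for each digit, this takes $\Oh(dq)$ gates.

Take the standard 3-CNF formula describing the computations of the extended circuit on valid inputs. For every address $j$ with $T_j=0$, add the clause
\[
\neg x_{1,j_1}\vee\dots\vee\neg x_{d,j_d}.
\]
This clause is violated exactly by the computations with address $j$. So the formula is satisfiable if and only if $(C,T)$ is a yes-instance. It has $N=\Oh(|C|+dq)$ variables, and so $N^d=\Oh(n)$ when $n\ge|C|^d$. A randomized compression of size $o(N^d)$ thus yields a sketch of length $n/200$, and Theorem~\ref{thm:lookup} applies.

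For \textsc{$d$-Hitting Set}, take the $2N$ literals as elements. The sets are the clauses and the pairs $\{x,\neg x\}$, and $k=N$. The hitting sets of size at most $k$ are exactly the satisfying assignments, so the same bound follows.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

We have shown that the standard lower bounds on kernel size follow from uniform assumptions, and that for OR-compositions $\NP\ne\coNP$ is enough. Can this be weakened to $\mathrm P\ne\NP$? The algorithm of Section~\ref{sec:or} uses nondeterminism only to find collisions, so it gives $\mathrm P=\NP$ whenever these can be found in polynomial time. The construction of Harnik and Naor~\cite{HN} suggests that a different idea is needed in general.

For deterministic AND-compressions, Proposition~\ref{prop:vv} is the only source of randomness in our proof. We do not know whether such a compression implies $\NP=\coNP$. For the oracle communication protocols of~\cite{DvM}, on the other hand, non-uniformity cannot be avoided. Only the bits sent to the oracle are counted there, so if $\NP\subseteq\mathrm P\adv$, then the oracle can simply reply with a circuit for SAT.

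Finally, Theorem~\ref{thm:sharp} invites questions about lower-order terms. By relabeling vertices, a graph can be encoded in polynomial time with $\binom N2-N\log N+\Oh(N)$ bits~\cite{Naor}. Is it possible to save $N^{1+\eps}$ bits while preserving the answer to \textsc{Independent Set}?

\begin{thebibliography}{99}\small

\bibitem{AH} W. Aiello and J. H{\aa}stad. Statistical zero-knowledge languages can be recognized in two rounds. \emph{J. Comput. Syst. Sci.}, 42(3), 1991.

\bibitem{BM} L. Babai and S. Moran. Arthur--Merlin games: a randomized proof system, and a hierarchy of complexity classes. \emph{J. Comput. Syst. Sci.}, 36(2), 1988.

\bibitem{Berman} P. Berman. Relationship between density and deterministic complexity of NP-complete languages. In \emph{ICALP}, 1978.

\bibitem{BDFH} H. L. Bodlaender, R. G. Downey, M. R. Fellows, and D. Hermelin. On problems without polynomial kernels. \emph{J. Comput. Syst. Sci.}, 75(8), 2009.

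\bibitem{BJK} H. L. Bodlaender, B. M. P. Jansen, and S. Kratsch. Kernelization lower bounds by cross-composition. \emph{SIAM J. Discrete Math.}, 28(1), 2014.

\bibitem{BHZ} R. B. Boppana, J. H{\aa}stad, and S. Zachos. Does co-NP have short interactive proofs? \emph{Inf. Process. Lett.}, 25(2), 1987.

\bibitem{CFM} Y. Chen, J. Flum, and M. M\"uller. Lower bounds for kernelizations and other preprocessing procedures. \emph{Theory Comput. Syst.}, 48(4), 2011.

\bibitem{Dell} H. Dell. AND-compression of NP-complete problems: streamlined proof and minor observations. \emph{Algorithmica}, 75(2), 2016.

\bibitem{DvM} H. Dell and D. van Melkebeek. Satisfiability allows no nontrivial sparsification unless the polynomial-time hierarchy collapses. \emph{J. ACM}, 61(4), 2014.

\bibitem{Drucker} A. Drucker. New limits to classical and quantum instance compression. \emph{SIAM J. Comput.}, 44(5), 2015.

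\bibitem{Fernau} H. Fernau, T. Fluschnik, D. Hermelin, A. Krebs, H. Molter, and R. Niedermeier. Diminishable parameterized problems and strict polynomial kernelization. \emph{Computability}, 9(1), 2020.

\bibitem{book} F. V. Fomin, D. Lokshtanov, S. Saurabh, and M. Zehavi. \emph{Kernelization: Theory of Parameterized Preprocessing}. Cambridge University Press, 2019.

\bibitem{FS} L. Fortnow and R. Santhanam. Infeasibility of instance compression and succinct PCPs for NP. \emph{J. Comput. Syst. Sci.}, 77(1), 2011.

\bibitem{Fortune} S. Fortune. A note on sparse complete sets. \emph{SIAM J. Comput.}, 8(3), 1979.

\bibitem{HN} D. Harnik and M. Naor. On the compressibility of NP instances and cryptographic applications. \emph{SIAM J. Comput.}, 39(5), 2010.

\bibitem{HKSWW} D. Hermelin, S. Kratsch, K. So{\l}tys, M. Wahlstr\"om, and X. Wu. A completeness theory for polynomial (Turing) kernelization. \emph{Algorithmica}, 71(3), 2015.

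\bibitem{IKO} Y. Ishai, E. Kushilevitz, and R. Ostrovsky. Sufficient conditions for collision-resistant hashing. In \emph{TCC}, 2005.

\bibitem{DFVS} M. Kundu, D. Lokshtanov, F. Panolan, M. S. Ramanujan, S. Saurabh, and M. Zehavi. Directed Feedback Vertex Set has no polynomial kernel. arXiv:2612.15451, 2026.

\bibitem{Naor} M. Naor. Succinct representation of general unlabeled graphs. \emph{Discrete Appl. Math.}, 28(3), 1990.

\bibitem{SV} A. Sahai and S. Vadhan. A complete problem for statistical zero knowledge. \emph{J. ACM}, 50(2), 2003.

\bibitem{Siv} D. Sivakumar. On membership comparable sets. \emph{J. Comput. Syst. Sci.}, 59(2), 1999.

\bibitem{VV} L. G. Valiant and V. V. Vazirani. NP is as easy as detecting unique solutions. \emph{Theor. Comput. Sci.}, 47, 1986.

\bibitem{Wlo} M. W{\l}odarczyk. Designing compact ILPs via fast witness verification. In \emph{IPEC}, LIPIcs 358, 16:1--16:18, 2025.

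\bibitem{Yap} C.-K. Yap. Some consequences of non-uniform conditions on uniform classes. \emph{Theor. Comput. Sci.}, 26, 1983.

\end{thebibliography}

\end{document}
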